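# Finiteness of Kazhdan–Lusztig cells in affine Weyl groups with arbitrary parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be any affine Weyl group. We prove that $W$ has finitely many left cells for every real weight function, with a bound independent of the weight function. We also prove that the left preorder is constant on the facets of a finite rational hyperplane arrangement in the space of weight functions. Lusztig's conjectures P1–P15 are not assumed.

## 1. Introduction

Let $(W,S)$ be an affine Weyl group. A *weight function* is a map $L:S\to\mathbb R$ taking equal values on conjugate generators. The weight functions form a real vector space $E$. Each $L\in E$ defines a Kazhdan–Lusztig left preorder $\preceq_L$ on $W$, whose equivalence classes are the left cells.

### Previous results

Guilhot [G1, Theorem 1.1] proved two finiteness statements in type $\tilde G_2$, for positive integral weights: only finitely many partitions into left cells occur, and each has finitely many cells. To our knowledge, the best results on these two questions are the following.

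* For equal parameters there are finitely many left cells (Lusztig [L2]). The same holds whenever the conjectures P1–P15 hold [L4, Theorem 18.2], in particular in the quasisplit case [L4, Chapter 16].
* In rank 2, Guilhot [G3] determined the cells for all parameters, and Guilhot and Parkinson [GP1, GP2] proved P1–P15. In higher rank P1–P15 are open for general parameters; see [DP, §2.3] for a recent list of known cases.
* In all ranks and for all positive parameters, the left cells in the lowest two-sided cell are known (Xi [X], Bremke [Br], Guilhot [G2]).
* Bonnafé [Bo, Conjectures 0(a) and A(a)] conjectured that the partition into cells is constant on the facets of a finite rational arrangement. This is easy for finite groups. For irreducible affine groups with more than one parameter it was known in rank at most 2. Bonnafé and Guilhot [BG] obtained results on the lowest two-sided cell.
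* Gunnells [Gu], using work of Du [Du], proved Casselman's conjecture for affine groups with equal parameters: the reduced words of a cell form a regular language. The unequal parameter case is raised in [GLP].

### The new result

Let $\Phi$ be an irreducible reduced root system, with root lattice $Q$ and Weyl group $W_0$. Let $W=Q\rtimes W_0$ be generated by the reflections in the hyperplanes $\langle x,\alpha^\vee\rangle=k$, where $\alpha\in\Phi$ and $k\in\mathbb Z$. Let $\mathfrak a$ be the fundamental alcove, and $S$ the set of reflections in its walls. The *$m$-Shi arrangement* consists of the hyperplanes with $\alpha>0$ and $-m<k\le m$.

**Theorem.** *Let $W$ be an affine Weyl group of any type and rank.*

1. *There is a finite set of rational linear hyperplanes in $E$ such that $\preceq_L$ depends only on the facet containing $L$. In particular, only finitely many partitions of $W$ into left, right or two-sided cells occur.*
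2. *For every $L\in E$ the number of left cells is finite. It is bounded by a constant depending only on $W$.*
3. *There is an integer $m$, depending only on $W$, with the following property. If $x^{-1}\mathfrak a$ and $y^{-1}\mathfrak a$ lie in the same region of the $m$-Shi arrangement, then $x$ and $y$ lie in the same left cell for every $L\in E$. Consequently, for every $L$, the reduced words of each left, right or two-sided cell form a regular language.*

This extends both parts of Guilhot's theorem to all affine types. The new types are $\tilde B_n$ and $\tilde C_n$ for $n\ge3$, and $\tilde F_4$. Part 1 proves Bonnafé's Conjecture 0(a) for affine Weyl groups, and his Conjecture A(a) for their real-valued weight functions. Reducible groups follow by taking products.

We do not prove P1–P15 or part (b) of Bonnafé's conjectures, and our constants are not explicit.

### Method and sources

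In a completed Hecke algebra we separate each Bernstein element $\theta_\lambda$ into a power of $v$ and a part of absolute value one. Symmetric functions in the latter parts are central and have operator norm at most one. Their constant terms make the vector space with basis $W$ a finitely generated module over $\mathbb Q[Q]^{W_0}$. Every left cell spans a direct summand of this module, which gives finiteness. The construction is uniform on cones of parameters, and this leads to part 1.

Completing with respect to $v^{-1}$ goes back to Lusztig [L2]. For finite groups, Geck [Ge1] used leading coefficients and sums of squares to detect left cell equivalence. The set $\Xi$ below is a crude version of the set of centres of Opdam's residual cosets [O]. We were guided by the relation between cells and tempered representations studied in [BK, GP1, GP2]. Step 1 of §6 is the specialisation argument of [Ge2, G1].

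## 2. Preliminaries

### 2.1. The weak order

Write $u\sqsubseteq w$ if $w=xu$ with $\ell(w)=\ell(x)+\ell(u)$. This holds exactly when every reflecting hyperplane separating $\mathfrak a$ from $u^{-1}\mathfrak a$ also separates $\mathfrak a$ from $w^{-1}\mathfrak a$.

For $\alpha\in\Phi$, let $k_\alpha(w)$ be the number of integers $k$ such that $\langle\cdot,\alpha^\vee\rangle$ is less than $k$ on $\mathfrak a$ and greater than $k$ on $w^{-1}\mathfrak a$. Then
$$u\sqsubseteq w\iff k_\alpha(u)\le k_\alpha(w)\ \text{ for all }\alpha\in\Phi. \tag{2.1}$$
By Dickson's lemma, every subset of $\mathbb N^n$ has finitely many minimal elements. This gives:

**Lemma 2.1.** *Every subset of $W$ has finitely many $\sqsubseteq$-minimal elements.*

### 2.2. Hecke algebras and cells

For an abelian group $\Gamma$, write $\mathbb Q[\Gamma]=\bigoplus_\gamma\mathbb Qv^\gamma$. Choose monomials $v_s$, equal for conjugate $s\in S$, and put $\delta_s=v_s-v_s^{-1}$. The Hecke algebra has a $\mathbb Q[\Gamma]$-basis $(T_w)_{w\in W}$, with
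$$T_sT_w=\begin{cases}T_{sw}& \text{if } sw>w,\\ T_{sw}+\delta_sT_w&\text{if } sw<w.\end{cases}$$
Let $\langle\,,\rangle$ be the bilinear form for which this basis is orthonormal. Let $\flat$ be the linear anti-automorphism $T_w\mapsto T_{w^{-1}}$. Left multiplication by $T_s$ has a symmetric matrix, so
$$\langle hx,y\rangle=\langle x,h^\flat y\rangle. \tag{2.2}$$

For $L\in E$, let $H_L$ be the algebra with $\Gamma=\mathbb R$ and $v_s=v^{L(s)}$. It has the ring involution given by $\overline{v^r}=v^{-r}$ and $\overline{T_w}=T_{w^{-1}}^{-1}$. The Kazhdan–Lusztig element $C_w=\sum_{y\le w}p_{y,w}T_y$ is the unique bar-invariant element with $p_{w,w}=1$ and only negative exponents in the other $p_{y,w}$; see [L4, Theorem 5.2] and [Bo, §2]. For $y<w$,
$$\overline{p_{y,w}}-p_{y,w}=\sum_{y<z\le w}r_{y,z}\,p_{z,w}, \tag{2.3}$$
where the $r_{y,z}$ are integer polynomials in the $\delta_s$, independent of $L$. For integral $L$ these are the usual $C_w$.

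Call $X\subseteq W$ *$L$-closed* if $I_X=\bigoplus_{w\in X}\mathbb Q[\mathbb R]C_w$ is a left ideal of $H_L$. Then $y\preceq_Lw$ means that every $L$-closed set containing $w$ contains $y$. The right preorder is obtained by inversion, and the two together generate the two-sided preorder.

If $w=xu$ and the lengths add, then
$$C_xC_u=C_w+\sum_{\ell(y)<\ell(w)}h_yC_y,\qquad \overline{h_y}=h_y. \tag{2.4}$$
In particular, $L$-closed sets are upward closed for $\sqsubseteq$.

### 2.3. Three quoted results

**(A) Boundedness** [L1, Theorem 7.2]. *The coefficients of $T_xT_y$ in the basis $(T_z)$ are polynomials in the $\delta_s$ of total degree at most $|\Phi^+|$.*

Lusztig states this for equal parameters. The general case follows because the multiplication rule gives polynomials with nonnegative integer coefficients, so no cancellation occurs when the $\delta_s$ are set equal.

**(B) The Bernstein presentation** ([L3, §3], [M, §4.2]). *There are linearly independent elements $\theta_\lambda$, for $\lambda\in Q$, with $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$. If $\lambda$ is dominant, then $\theta_\lambda=T_{t_\lambda}$, where $t_\lambda$ is the translation by $\lambda$. Their span $\mathcal A$ and the $T_s$ with $s\in S\cap W_0$ generate the Hecke algebra. Let $W_0$ act on $\mathcal A$ by $w(\theta_\lambda)=\theta_{w\lambda}$. For a simple root $\alpha$ and $s=s_\alpha$,*
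$$aT_s-T_s\,s(a)=(\delta_s+\delta_{s^*}\theta_{-\alpha})\,\frac{a-s(a)}{1-\theta_{-2\alpha}}\qquad(a\in\mathcal A). \tag{2.5}$$
*Here $s^*$ is the affine simple reflection if $\langle Q,\alpha^\vee\rangle=2\mathbb Z$, and $s^*=s$ otherwise. The right side lies in $\mathcal A$. In particular, $\mathcal A^{W_0}$ is central.*

**(C) Spectra of Banach rings** [Be, Theorem 1.2.1, Corollary 1.2.4, Theorem 1.3.1]. *Let $B$ be a commutative ring, complete for a submultiplicative norm $\nu$ with $\nu(1)=1$. Let $\mathcal M(B)$ be the set of multiplicative seminorms $\chi\le\nu$ with $\chi(1)=1$. This set is nonempty. An element $b$ is invertible if and only if $\chi(b)\neq0$ for all $\chi\in\mathcal M(B)$. Moreover,*
$$\lim_{k\to\infty}\nu(b^k)^{1/k}=\max_{\chi\in\mathcal M(B)}\chi(b).$$

## 3. Cones and completions

### 3.1. Cones

Put $\epsilon_s(L)=L(s)$. A linear form on $E$ is *rational* if it is a $\mathbb Q$-combination of the $\epsilon_s$. A *cone* is a nonempty set $\sigma\subseteq E$ defined by finitely many conditions $\gamma=0$ or $\gamma<0$, with $\gamma$ rational. It is open in its linear span $E_\sigma$. Fix a cone $\sigma$, and restrict all linear forms to $E_\sigma$.

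Let $\beta_1,\dots,\beta_j$ be linearly independent roots, with $j\ge0$. Write the orthogonal projection of $\lambda\in Q$ to their span as $\sum_i c_i(\lambda)\beta_i$. The $c_i(\lambda)$ are rational. Each choice of $\gamma_1,\dots,\gamma_j\in\{\pm\epsilon_s\pm\epsilon_t:s,t\in S\}$ gives a homomorphism
$$\xi:Q\to E_\sigma^*,\qquad \xi(\lambda)=\sum_ic_i(\lambda)\gamma_i. \tag{3.1}$$
Let $\Xi$ be the set of all homomorphisms obtained in this way. It is finite and stable under $W_0$.

Let $\Gamma\subset E_\sigma^*$ be the group generated by the $\epsilon_s$ and all the $\xi(\lambda)$. It is a full lattice in $E_\sigma^*$. Put
$$M=\{\gamma\in\Gamma:\gamma\le0\text{ on }\sigma\}.$$
This monoid is finitely generated, by Gordan's lemma. Its nonzero elements are strictly negative on $\sigma$, because $\sigma$ is open in $E_\sigma$.

Call $\sigma$ *admissible* if each of the forms
$$\epsilon_s\quad(s\in S),\qquad\qquad \xi(\alpha)-\xi'(\alpha)\quad(\xi,\xi'\in\Xi,\ \alpha\text{ simple})$$
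has constant sign ($+$, $-$ or $0$) on $\sigma$. Cutting by their kernels divides any cone into finitely many admissible cones.

### 3.2. Norms

Let $\mathbf H$ be the Hecke algebra over $\mathbb Q[\Gamma]$ with $v_s=v^{\epsilon_s}$. Throughout, $P$ denotes a nonempty finite subset of $\sigma$. For $h=\sum a_{\gamma,w}v^\gamma T_w$ with $a_{\gamma,w}\in\mathbb Q$, put
$$|h|_P=\max\{\exp\gamma(L):a_{\gamma,w}\ne0,\ L\in P\},\qquad \|h\|_P=\sup_{w\in W}|hT_w|_P,$$
with $|0|_P=0$. Both norms are ultrametric, and nonzero rational numbers have norm $1$. We have
$$|h|_P\le\|h\|_P\le\kappa_P|h|_P,\qquad |hh'|_P\le\|h\|_P|h'|_P,\qquad \|hh'\|_P\le\|h\|_P\|h'\|_P, \tag{3.2}$$
where the constant $\kappa_P$ exists by (A).

The completion $\mathbf H_P$ is therefore a ring. It consists of the formal series $\sum a_{\gamma,w}v^\gamma T_w$ having, for each $\varepsilon>0$, only finitely many terms of norm greater than $\varepsilon$. If $P\subseteq P'$, then $\mathbf H_{P'}$ is a subring of $\mathbf H_P$. Put
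$$\mathbf H_\sigma=\bigcap_P\mathbf H_P,\qquad \mathbf H_\sigma^\circ=\{h\in\mathbf H_\sigma:|h|_P\le1\text{ for all }P\}.$$
An element of $\mathbf H_\sigma$ lies in $\mathbf H_\sigma^\circ$ exactly when all its exponents lie in $M$.

Define norms $|\cdot|$ and $\|\cdot\|$ on $H_L$ in the same way, using $|v^r|=\exp r$. They satisfy the analogue of (3.2). Let $\widehat H_L$ be the completion. The map $\flat$, the bilinear form and (2.2) extend to it by continuity.

For $L\in P$, the substitution $v^\gamma\mapsto v^{\gamma(L)}$ is a ring homomorphism $\mathbf H_P\to\widehat H_L$, written $h\mapsto h(L)$. It increases neither norm.

**Lemma 3.1.** *If $z\in\mathbf H$ is central, then $\|z^2\|_P=\|z\|_P^2$.*

*Proof.* We first show that $|\langle x,x\rangle|_P=|x|_P^2$ for nonzero $x=\sum a_{\gamma,w}v^\gamma T_w\in\mathbf H$. The inequality $\le$ is clear. Choose $L\in P$ at which $|x|_P$ is attained, and a total group order on $\Gamma$ refining comparison of values at $L$. Let $\gamma$ be the largest exponent of $x$. The coefficient of $v^{2\gamma}$ in $\langle x,x\rangle$ is $\sum_wa_{\gamma,w}^2>0$, which gives equality.

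Since $z$ commutes with $z^\flat$, (2.2) gives $\langle z^\flat x,z^\flat x\rangle=\langle zx,zx\rangle$. Hence $|z^\flat x|_P=|zx|_P$ for all $x$. It follows that
$$|zT_w|_P^2=|\langle z^\flat zT_w,T_w\rangle|_P\le|z^\flat zT_w|_P=|z^2T_w|_P.$$
Take the supremum over $w$. The reverse inequality is in (3.2). ∎

### 3.3. Constant terms

Let $V$ be the $\mathbb Q$-vector space with basis $([w])_{w\in W}$. For $X\subseteq W$, let $V_X$ be the span of the $[w]$ with $w\in X$.

For $h\in\mathbf H_\sigma^\circ$, or for $h\in\widehat H_L$ with $|h|\le1$, define the *constant term*
$$\operatorname{ct}(h)=\sum_wa_{0,w}[w]\in V.$$
This sum is finite. Since nonzero elements of $M$ are negative on $\sigma$,
$$\operatorname{ct}(h(L))=\operatorname{ct}(h)\qquad(h\in\mathbf H_\sigma^\circ,\ L\in\sigma). \tag{3.3}$$
For nonzero $h\in\widehat H_L$ with $|h|=\exp r$, the *leading term* is $\operatorname{lt}(h)=\operatorname{ct}(v^{-r}h)$. It is nonzero.

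**Lemma 3.2.** *Let $c_w\in\widehat H_L$, for $w\in X$, satisfy $|c_w-T_w|<1$. Then every nonzero $h$ in the closure of their $\mathbb Q[\mathbb R]$-span has $\operatorname{lt}(h)\in V_X$. In particular, this holds for the closure $\widehat I_X$ of $I_X$.*

*Proof.* A nonzero finite sum $h=\sum a_wc_w$ satisfies $|h-\sum a_wT_w|<|\sum a_wT_w|$. So it has the same leading term as $\sum a_wT_w$. A general $h$ is at distance less than $|h|$ from such a sum, and has the same leading term as that sum. ∎

## 4. Central elements of norm at most one

In §§4 and 5 the cone $\sigma$ is admissible. Let $\mathcal A\subset\mathbf H$ be as in (B). Put $\mathcal C=\{\pm v_s^{\pm1}v_t^{\pm1}:s,t\in S\}$, with independent signs. For $\alpha\in\Phi$ and $\lambda\in Q$, define
$$n_\alpha=\prod_{c\in\mathcal C}(1-c\,\theta_\alpha),\qquad n(\lambda)=\prod_{\alpha\in\Phi,\ \langle\lambda,\alpha^\vee\rangle\ne0}n_\alpha.$$
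Then $w(n(\lambda))=n(w\lambda)$ for $w\in W_0$.

**Lemma 4.1.** *For every $\lambda\in Q$ we have $\sup_{k\ge0}\|n(\lambda)\theta_{k\lambda}\|_P<\infty$.*

*Proof.* We use the standard intertwining elements. Let $\alpha$ be simple and $s=s_\alpha$. Write $a'=s(a)$ for $a\in\mathcal A$, and put
$$x=\theta_{-\alpha},\qquad D=1-x^2,\qquad G=\delta_s+\delta_{s^*}x,\qquad \iota=DT_s-G.$$
Relation (2.5) gives $a\iota=\iota a'$ for all $a\in\mathcal A$. Therefore
$$\iota^2=D'\iota T_s-G'\iota=DD'+GG'+(\delta_sDD'-D'G-DG')T_s.$$
The last bracket vanishes, because $DD'=D+D'$ and $D'x+Dx^{-1}=0$. Expanding what remains gives $\iota^2=dd'$, where
$$d=v_s+\delta_{s^*}x-v_s^{-1}x^2=v_s(1+v_s^{-1}v_{s^*}x)(1-v_s^{-1}v_{s^*}^{-1}x).$$
Thus $n_\alpha n_{-\alpha}=q\,\iota^2$ for some $q\in\mathcal A$.

Let $n^-(\lambda)$ be the product of $n_\beta n_{-\beta}$ over the positive roots $\beta$ with $\langle\lambda,\beta^\vee\rangle<0$. It divides $n(\lambda)$, so it suffices to bound $n^-(\lambda)\theta_{k\lambda}$. We use induction on the number of these roots.

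If there are none, then $\theta_{k\lambda}=T_{t_{k\lambda}}$ has norm at most $\kappa_P$. Otherwise choose a simple root $\alpha$ among them, and put $\mu=s_\alpha\lambda$. The number of roots for $\mu$ is one less, and $n^-(\lambda)=n_\alpha n_{-\alpha}\,s_\alpha(n^-(\mu))$. Hence
$$n^-(\lambda)\theta_{k\lambda}=q\,\iota\,\bigl(n^-(\mu)\theta_{k\mu}\bigr)\,\iota,$$
which is bounded in $k$ by induction. ∎

Let $B_P$ be the completion of $\mathcal A$ for the norm
$$\nu_P(a)=\max_{w\in W_0}\|w(a)\|_P.$$
It is a commutative Banach ring on which $W_0$ acts isometrically. The inclusion $\mathcal A\subset\mathbf H$ extends to a ring homomorphism $j:B_P\to\mathbf H_P$ with $\|j(b)\|_P\le\nu_P(b)$.

Every $\chi\in\mathcal M(B_P)$ is at most $1$ on $\mathbb Q$. It is therefore ultrametric, and equal to $1$ on $\mathbb Q^\times$.

**Lemma 4.2.** *For each $\chi\in\mathcal M(B_P)$ there are unique $L_\chi\in\sigma$ and $\xi\in\Xi$ such that*
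$$\log\chi(v^\gamma)=\gamma(L_\chi),\qquad \log\chi(\theta_\lambda)=\xi(\lambda)(L_\chi)\qquad(\gamma\in\Gamma,\ \lambda\in Q).$$

We call $\xi$ the *type* of $\chi$.

*Proof.* The homomorphism $\gamma\mapsto\log\chi(v^\gamma)$ is evaluation at a unique point $L_\chi\in E_\sigma$. Inside $E_\sigma$, the cone $\sigma$ is defined by inequalities $\gamma<0$ with $\gamma\in\Gamma$. For each of them, $\chi(v^\gamma)\le\nu_P(v^\gamma)<1$. So $L_\chi\in\sigma$.

Put $\phi(\lambda)=\log\chi(\theta_\lambda)$, and extend $\phi$ linearly to $\mathbb Q\otimes Q$. Let $\Phi_\chi=\{\alpha\in\Phi:\chi(n_\alpha)=0\}$. If $\alpha\in\Phi_\chi$, then $\chi(1-c\theta_\alpha)=0$ for some $c\in\mathcal C$, so $\chi(c\theta_\alpha)=1$. Thus $\phi(\alpha)$ has the form $(\pm\epsilon_s\pm\epsilon_t)(L_\chi)$.

If $\lambda\in Q$ is orthogonal to $\Phi_\chi$, then $\chi(n(\lambda))\ne0$. Lemma 4.1, applied to each $w\lambda$, shows that $\nu_P(n(\lambda)\theta_\lambda^k)$ is bounded for $k\ge0$. Hence $\phi(\lambda)\le0$. The same argument applies to $-\lambda$, so $\phi(\lambda)=0$.

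Choose $\beta_1,\dots,\beta_j\in\Phi_\chi$ forming a basis of the span of $\Phi_\chi$. We have shown that $\phi(\lambda)=\sum_ic_i(\lambda)\phi(\beta_i)$ for all $\lambda\in Q$. This is the value at $L_\chi$ of a homomorphism of the form (3.1).

Finally, two distinct elements of $\Xi$ differ on some simple root. By admissibility, their difference on that root does not vanish at $L_\chi$. This gives uniqueness. ∎

**Lemma 4.3.** *For each $\xi\in\Xi$ there is a unique idempotent $e_\xi\in B_P$ such that $\chi(e_\xi)=1$ if $\chi$ has type $\xi$, and $\chi(e_\xi)=0$ otherwise. These idempotents are orthogonal and have sum $1$. They satisfy $w(e_\xi)=e_{\xi\circ w^{-1}}$ for $w\in W_0$.*

*Proof.* By the limit formula in (C), an idempotent on which every $\chi$ vanishes is zero. Applying this to $e(1-e')$ and $e'(1-e)$ shows that idempotents $e,e'$ with the same values on $\mathcal M(B_P)$ are equal. So all the assertions follow from existence.

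Fix a simple root $\alpha$. By admissibility, the distinct forms $\xi(\alpha)$ can be listed so that $\gamma_1<\dots<\gamma_r$ everywhere on $\sigma$. Fix $i<r$ and put $y=v^{-\gamma_i-\gamma_{i+1}}\theta_{2\alpha}$. Let $U$ be the set of those $\chi$ whose type $\xi$ has $\xi(\alpha)\in\{\gamma_1,\dots,\gamma_i\}$. By Lemma 4.2, $\chi(y)<1$ on $U$ and $\chi(y)>1$ off $U$.

By (C), the element $g=(1+y)^{-1}$ exists. We have $\chi(g-1)<1$ on $U$ and $\chi(g)<1$ off $U$. So $b=g^2-g$ has $\chi(b)<1$ for all $\chi$, and (C) gives $\nu_P(b^k)\to0$. The binomial series for $(1+4b)^{-1/2}$ therefore converges. Put
$$e=\tfrac12+(g-\tfrac12)(1+4b)^{-1/2}.$$
Since $(g-\frac12)^2=\frac14(1+4b)$, the element $e$ is idempotent. Also $\chi(e-g)\le\chi(b)<1$. Thus $\chi(e)=1$ on $U$, and $\chi(e)=0$ off $U$.

A type is determined by its values on the simple roots. So each $e_\xi$ can be obtained as a product of such idempotents $e$ and their complements $1-e$. ∎

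Define
$$\omega_\lambda=\sum_{\xi\in\Xi}v^{-\xi(\lambda)}e_\xi\theta_\lambda\in B_P\qquad(\lambda\in Q). \tag{4.1}$$
By Lemmas 4.2 and 4.3,
$$\omega_0=1,\qquad \omega_\lambda\omega_\mu=\omega_{\lambda+\mu},\qquad w(\omega_\lambda)=\omega_{w\lambda},\qquad \chi(\omega_\lambda)=1\ \text{ for all }\chi.$$
So $\lambda\mapsto\omega_\lambda$ extends to a $W_0$-equivariant algebra homomorphism $\omega:\mathbb Q[Q]\to B_P$. Put
$$\mathcal Z=\mathbb Q[Q]^{W_0},\qquad \zeta(f)=j(\omega(f))\quad(f\in\mathcal Z).$$

**Proposition 4.4.** *The formal series $\zeta(f)$ is independent of $P$. The map $\zeta$ is an algebra homomorphism from $\mathcal Z$ to the centre of $\mathbf H_\sigma$, and $\|\zeta(f)\|_P\le1$ for all $f$ and $P$.*

*Proof.* Let $P\subseteq P'$. The identity of $\mathcal A$ extends to a homomorphism $B_{P'}\to B_P$ that does not increase norms and is compatible with the maps $j$. Pulling back a seminorm along it preserves its type. By uniqueness it sends $e_\xi$ to $e_\xi$, and hence $\omega(f)$ to $\omega(f)$. This proves independence of $P$.

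Let $b=\omega(f)$. It is $W_0$-invariant. Averaging an approximating sequence over $W_0$ shows that $b$ is a limit of elements $z\in\mathcal A^{W_0}$. These are central in $\mathbf H$, so $j(b)$ is central.

For such $z$ we have $\nu_P(z)=\|z\|_P$, and Lemma 3.1 gives $\nu_P(z^{2^k})=\nu_P(z)^{2^k}$. By continuity the same identity holds for $b$. Now (C) gives
$$\|\zeta(f)\|_P\le\nu_P(b)=\max_\chi\chi(b)\le1,$$
because $b$ is a rational linear combination of the $\omega_\lambda$. ∎

## 5. Finitely many left cells

By Proposition 4.4, $\zeta(f)T_w\in\mathbf H_\sigma^\circ$. Define a linear operator on $V$ by
$$f\cdot[w]=\operatorname{ct}(\zeta(f)T_w).$$
For $L\in\sigma$, write $\zeta_L(f)=\zeta(f)(L)$. This is a central element of $\widehat H_L$ with $\|\zeta_L(f)\|\le1$. Multiplication by it preserves the set of elements of norm less than $1$. With (3.3), this gives
$$\operatorname{ct}(\zeta_L(f)h)=f\cdot\operatorname{ct}(h)\qquad(h\in\widehat H_L,\ |h|\le1). \tag{5.1}$$
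In particular, $V$ is a $\mathcal Z$-module.

**Proposition 5.1.** *The $\mathcal Z$-module $V$ is finitely generated.*

*Proof.* Choose $L\in\sigma$ with $\gamma(L)\in\mathbb Z$ for all $\gamma\in\Gamma$. A suitable multiple of any rational point of $\sigma$ will do. Let $\pi:B_{\{L\}}\to\widehat H_L$ be $j$ followed by specialisation at $L$.

By the Hilbert–Noether theorem, $\mathcal Z$ is Noetherian, and $\mathbb Q[Q]$ is generated as a $\mathcal Z$-module by finitely many $\lambda_1,\dots,\lambda_n\in Q$. Hence
$$\pi(\omega_\lambda)\in\sum_{i=1}^n\zeta_L(\mathcal Z)\,\pi(\omega_{\lambda_i})\qquad(\lambda\in Q). \tag{5.2}$$
In particular, the elements $\pi(\omega_\lambda)$ have bounded norm.

Let $\lambda$ be dominant. By (4.1), for $k\ge0$,
$$v^{k\xi(\lambda)(L)}\pi(e_\xi)=\pi(e_\xi)\,T_{t_{k\lambda}}\,\pi(\omega_{-k\lambda}).$$
The right side is bounded in $k$. So the integer $\xi(\lambda)(L)$ is nonpositive whenever $\pi(e_\xi)\ne0$.

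The polynomial ring $R=\mathcal Z[v^{-1}]$ is Noetherian. It acts on $\widehat H_L$ by central elements, through $\zeta_L$. By the previous paragraph and (5.2), for dominant $\lambda$ we have
$$T_{t_\lambda}=\sum_\xi v^{\xi(\lambda)(L)}\pi(e_\xi\omega_\lambda)\ \in\ \sum_{\xi,i}R\,\pi(e_\xi\omega_{\lambda_i}).$$

Every $w\in W$ lies in $W_0t_\lambda W_0$ for some dominant $\lambda$. For all $x\in W$ and $s\in S$ we have $T_{sx}=T_s^{\pm1}T_x$ and $T_{xs}=T_xT_s^{\pm1}$, with suitable signs. Thus $T_w=hT_{t_\lambda}h'$, where $h$ and $h'$ belong to the finite set of products of at most $|\Phi^+|$ factors $T_s^{\pm1}$. So all the $T_w$ lie in the finitely generated $R$-module
$$\sum_{h,h',\xi,i}R\;h\,\pi(e_\xi\omega_{\lambda_i})\,h'.$$

Since $R$ is Noetherian, the submodule generated by all the $T_w$ is generated by finitely many of them, say by the $T_u$ with $u\in F$. Each $T_w$ is then a finite sum
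$$T_w=\sum_{u\in F}\sum_{k\ge0}v^{-k}\zeta_L(f_{u,k})T_u.$$
Taking constant terms gives $[w]=\sum_{u\in F}f_{u,0}\cdot[u]$. ∎

Join $y$ and $w$ by an edge if $[y]$ occurs in $f\cdot[w]$ for some $f\in\mathcal Z$. Call the connected components of this graph on $W$ the *blocks* of $\sigma$.

**Proposition 5.2.** *There are finitely many blocks. For every $L\in\sigma$, each block is contained in a left cell for $L$.*

*Proof.* The $\mathcal Z$-module $V$ is the direct sum of the nonzero submodules $V_X$, where $X$ runs over the blocks. By Proposition 5.1 there are only finitely many summands.

Let $L\in\sigma$, and suppose that $[y]$ occurs in $f\cdot[w]$. Put $z=\zeta_L(f)$. For any $L$-closed set $X$, the closure $\widehat I_X$ is a left ideal of $\widehat H_L$.

If $w\in X$, then $zC_w\in\widehat I_X$. Its constant term is $f\cdot[w]$, by (5.1). Lemma 3.2 gives $y\in X$.

Conversely, let $y\in X$. By (2.2), the matrix of left multiplication by $z^\flat$ in the basis $(T_x)$ is the transpose of that of $z$. Thus $\|z^\flat\|\le1$, and $[w]$ occurs in $\operatorname{ct}(z^\flat T_y)=\operatorname{ct}(z^\flat C_y)$. Since $z^\flat C_y\in\widehat I_X$, Lemma 3.2 gives $w\in X$.

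So $y$ and $w$ belong to the same $L$-closed sets, and hence to the same left cell. ∎

The space $E$ is a finite union of admissible cones. So Proposition 5.2 proves part 2 of the Theorem. It also shows that only finitely many left preorders occur, because on each admissible cone they are preorders on a fixed finite set of blocks.

## 6. Dependence on the parameters

**Proposition 6.1.** *Every cone $\sigma$ is a finite union of cones on each of which $\preceq_L$ is constant.*

*Proof.* We use induction on $\dim E_\sigma$. Cutting $\sigma$ by finitely many rational hyperplanes of $E_\sigma$ gives finitely many cones. Those of smaller dimension are covered by induction. We may therefore, finitely many times, make such a cut and replace $\sigma$ by an arbitrary piece of full dimension. We call this *shrinking* $\sigma$. In dimension zero no cuts are needed.

First shrink so that $\sigma$ is admissible. Further shrinking may enlarge $M$, but it does not change $\Gamma$, the series $\zeta(f)$, the module $V$ or the blocks.

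By Propositions 5.1 and 5.2 and Lemma 2.1, there is a finite set $F\subset W$ such that:

* the $[u]$ with $u\in F$ generate $V$ over $\mathcal Z$;
* $F$ contains the $\sqsubseteq$-minimal elements of every block.

**Step 1: making finitely many $C_u$ uniform.** After shrinking, there are elements $\mathbf C_u\in\mathbf H\cap\mathbf H_\sigma^\circ$, for $u\in F$, such that $\mathbf C_u(L)=C_u$ in $H_L$ for every $L\in\sigma$.

We construct the coefficients $\mathbf p_{y,u}$ by descending induction on $y\le u$, starting with $\mathbf p_{u,u}=1$. At each stage, the right side of (2.3) is the specialisation of a single element $q\in\mathbb Q[\Gamma]$. Shrink so that each exponent of $q$ has constant sign on $\sigma$. Let $-\mathbf p_{y,u}$ be the sum of the terms of $q$ with negative exponent. By (2.3), $\mathbf p_{y,u}$ specialises to $p_{y,u}$ at every $L\in\sigma$. There are only finitely many stages.

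**Step 2: a uniform basis.** For each $w\in W$, write $[w]=\sum_uf_{w,u}\cdot[u]$, where $u$ runs over the elements of $F$ in the block of $w$. For $w\in F$, take the trivial expression $[w]=1\cdot[w]$. Put
$$b_w=\sum_u\zeta(f_{w,u})\,\mathbf C_u\in\mathbf H_\sigma^\circ.$$
By (3.3) and (5.1), $\operatorname{ct}(b_w)=[w]$. So all exponents of $b_w-T_w$ lie in $M\setminus\{0\}$. Since $M$ is finitely generated, for each $P$ there is a constant $\rho_P<1$ such that
$$|b_w-T_w|_P\le\rho_P\qquad\text{for all }w\in W.$$

Let $\Psi$ be the continuous $\mathbb Q[\Gamma]$-linear map of $\mathbf H_P$ with $\Psi(T_w)=b_w$. It is a bijective isometry for $|\cdot|_P$, with inverse $\sum_{k\ge0}(1-\Psi)^k$. These maps are compatible as $P$ varies. So the formula
$$\Psi^{-1}(T_sb_w)=\sum_yg^s_{y,w}T_y$$
defines formal series $g^s_{y,w}$ in the monomials $v^\gamma$, independent of $P$.

Let $\eta_s\in\{\pm\epsilon_s\}$ be nonnegative on $\sigma$. The multiplication rule gives $\|v^{-\eta_s}T_s\|_P\le1$ for all $P$. Therefore
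$$\text{all exponents of }g^s_{y,w}\text{ lie in }\eta_s+M. \tag{6.1}$$

For $L\in\sigma$, the map $T_w\mapsto b_w(L)$ likewise extends to a bijective isometry of $\widehat H_L$. Thus the $b_w(L)$ form a topological basis of $\widehat H_L$, and
$$T_s\,b_w(L)=\sum_yg^s_{y,w}(L)\,b_y(L).$$

**Step 3: a criterion for closedness.** *Let $L\in\sigma$ and let $X$ be a union of blocks. Then $X$ is $L$-closed if and only if*
$$g^s_{y,w}(L)=0\qquad\text{for all }s\in S,\ w\in X,\ y\notin X. \tag{6.2}$$

Let $N_X$ be the closed span of the $b_w(L)$ with $w\in X$. Then $\widehat H_L=N_X\oplus N_{W\setminus X}$. Condition (6.2) says exactly that $N_X$ is stable under left multiplication by $H_L$.

Suppose that $X$ is $L$-closed. The left ideal $\widehat I_X$ contains $C_u$ for all $u\in F\cap X$. By the definition of $b_w$, it therefore contains $N_X$. Lemma 3.2 gives $\widehat I_X\cap N_{W\setminus X}=0$. Hence $N_X=\widehat I_X$, and (6.2) holds.

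Conversely, suppose that $N_X$ is stable under $H_L$. We show by induction on length that $C_w\in N_X$ for all $w\in X$. Choose $u\in F$ in the block of $w$ with $u\sqsubseteq w$, and write $w=xu$. Since $C_u=b_u(L)$, we have $C_xC_u\in N_X$. By (2.4) and the induction hypothesis,
$$h=C_w+\sum_{y\notin X}h_yC_y\in N_X,$$
where the sum is finite and each $h_y$ is bar-invariant.

A nonzero bar-invariant element of $\mathbb Q[\mathbb R]$ has norm at least $1$. So if some $h_y$ were nonzero, $\operatorname{lt}(h)$ would involve some $[y]$ with $y\notin X$. This contradicts Lemma 3.2 for $N_X$. Hence $C_w=h\in N_X$, which completes the induction.

Thus $I_X\subseteq N_X$. Also $I_{W\setminus X}\cap N_X=0$, by Lemma 3.2. It follows that $I_X=H_L\cap N_X$, which is a left ideal of $H_L$. This proves the criterion.

**Step 4: conclusion.** Let $g$ be a nonzero series among the $g^s_{y,w}$, and let $\Sigma$ be its set of exponents. By (6.1) and Dickson's lemma, there is a finite subset $\Sigma_0\subseteq\Sigma$ with $\Sigma\subseteq\Sigma_0+M$.

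Suppose that $L\in\sigma$ gives pairwise distinct values to the elements of $\Sigma_0$. Nonzero elements of $M$ are negative at $L$. So $\gamma(L)$ attains its maximum over $\Sigma$ at exactly one exponent, and hence $g(L)\ne0$. The zeros of $g$ in $\sigma$ therefore lie on finitely many rational hyperplanes of $E_\sigma$.

There are only finitely many unions of blocks $X$. For each of them there are two cases.

* All the series $g^s_{y,w}$ with $w\in X$ and $y\notin X$ are zero. Then $X$ is $L$-closed for every $L\in\sigma$.
* One of these series is nonzero. We shrink $\sigma$ so that this series vanishes nowhere on it. Then $X$ is $L$-closed for no $L\in\sigma$.

By Proposition 5.2, every $L$-closed set is a union of blocks. So, after these finitely many shrinkings, the family of $L$-closed sets is independent of $L\in\sigma$. This family determines $\preceq_L$. ∎

## 7. Proof of the Theorem

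**Part 1.** Apply Proposition 6.1 to the cone $E$. Take the kernels of all the nonzero forms used to define the resulting cones. A facet of this finite arrangement that meets one of the cones is contained in it. So $\preceq_L$ is constant on each facet. The right and two-sided preorders are determined by $\preceq_L$.

**Part 2** was proved at the end of §5.

**Part 3.** By Proposition 5.2, only finitely many subsets $X\subseteq W$ are $L$-closed for some $L\in E$. Each is upward closed for $\sqsubseteq$, and has finitely many minimal elements by Lemma 2.1. Choose $m\ge1$ such that $k_\alpha(u)\le m$ for all these minimal elements $u$ and all $\alpha\in\Phi$.

By (2.1), whether $w$ lies in any such $X$ depends only on the numbers $\min(k_\alpha(w),m)$. These numbers record exactly the region of the $m$-Shi arrangement containing $w^{-1}\mathfrak a$. This proves the first assertion.

For regularity we argue as in [Gu]. A word $s_1\cdots s_n$ for $w^{-1}$ defines the gallery $(s_1\cdots s_i\,\mathfrak a)_i$. Its $i$-th step crosses a hyperplane in the direction of a root $\alpha_i\in\Phi$. This root is determined by $s_i$ and the image of $s_1\cdots s_{i-1}$ in $W_0$.

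The word is reduced exactly when no hyperplane is crossed twice, that is, when no two of the $\alpha_i$ are opposite. In that case $k_\alpha(w)=\#\{i:\alpha_i=\alpha\}$. So a finite automaton with states $W_0\times\{0,\dots,m\}^\Phi$, together with one failure state, tests reducedness and computes the region of $w^{-1}\mathfrak a$. Regular languages are closed under reversal and finite unions, so the assertion follows for left, right and two-sided cells. ∎
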